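# Representability over a Prime Field Has Finitely Many Forbidden Minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A forbidden minor for a field is a matroid that is not representable over that field although all its proper minors are. Rota conjectured that every finite field has only finitely many. We prove this for all prime fields, without using a structure theorem for minor-closed classes. The main tool is a theorem on pairs of matrices over an arbitrary finite field: if many rows are indispensable for preserving one entry, then there is a long nested sequence of separations of bounded order.

## 1 Introduction

A matrix $A$ over a field $\mathbb F$ *represents* the matroid of linear dependence among the columns of $[I\mid A]$. We identify the elements of this matroid with the rows and columns of $A$, and we follow Oxley [14] for terminology. A *forbidden minor for $\mathbb F$* is a minor-minimal matroid that has no representation over $\mathbb F$.

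Such obstructions serve as certificates in recognition problems. For instance, Walter's algorithm for series-parallel matrices [19] justifies a negative answer by a wheel or by $U_{2,4}$, which is Tutte's forbidden minor for $\mathrm{GF}(2)$. The basic question about representability certificates is due to Rota [16].

**Problem 1.** Determine whether every finite field has only finitely many forbidden minors.

The answer is positive for $\mathrm{GF}(2)$, for $\mathrm{GF}(3)$ [3, 17] and for $\mathrm{GF}(4)$ [4]. Every finite field has finitely many forbidden minors of any given branch-width [9]. The case $\mathrm{GF}(5)$ was reduced to the Bounded Canopy Conjecture in [13]. Geelen, Gerards and Whittle announced a solution for all finite fields, based on their structure theory for matroid minors [6]. Tools for that theory are still appearing [7], and to our knowledge no complete proof is available for a field with more than four elements.

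**Theorem 2.** For every prime $p$ there are only finitely many forbidden minors for $\mathrm{GF}(p)$.

**Contribution.** First, we prove Theorem 2. In particular, a bounded number of rank evaluations certifies non-representability over $\mathrm{GF}(p)$, where quadratically many were known to suffice [10]. Second, we replace the structure theory by a direct statement about matrices, Theorem 3, which holds over every finite field. We do not settle Problem 1 for non-prime fields, and we give no explicit bound.

Comparing a forbidden minor with a represented matroid that has some of the same single-element deletions is the established strategy [4, 6, 13]. Theorem 3 is a relative of the vital linkage theorem [15] and of the fragility conjectures studied in [8]. Its proof borrows indiscernible sequences and double limits from model theory (see [18]). Our use of tangles to select deletable elements follows an idea of Geelen and van Zwam [11].

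**Outline.** Section 2 states the matrix theorem and introduces chains and bands. Section 3 excludes long paths in bands, and Section 4 deduces the matrix theorem. Section 5 proves Theorem 2.

**Conventions.** Several proofs concern an infinite sequence of matrices or matroids. Then *bounded* means bounded along the sequence, while *many* and *long* refer to numbers that tend to infinity, as slowly as we wish. We pass to subsequences without comment. Given many ordered objects, Ramsey's theorem lets us retain many on which any datum of one or two objects with boundedly many possible values is constant. We call this *thinning*.

We write $\lambda(X)=r(X)+r(E\setminus X)-r(E)$. For a represented matroid this is the sum of the ranks of the two submatrices between $X$ and $E\setminus X$. A *$k$-nest* is a strictly increasing sequence of sets $X$ with $\lambda(X)\le k$.

## 2 Essential elements

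In Sections 2–4, $\mathbb F$ is any finite field, $p$ is its characteristic, and $\mathbb K=\mathbb F\times\mathbb F$. A matrix over $\mathbb K$ is *consistent* if each subdeterminant is zero or a unit. Equivalently, its two coordinates represent the same matroid.

An *instance* is a consistent matrix $A$ with an arbitrary column vector $x$ and an arbitrary row vector $y$. Assign *multipliers* $u_c\in\mathbb K$ to the columns and $\mu_r\in\mathbb K$ to the rows. The *value* of row $r$ is then $(x+Au)_r$, and that of column $c$ is $(y+\mu A)_c$.

The pair $(u,\mu)$ is a *rerouting* if $yu=0$ and every element with a nonzero multiplier has value zero. An element is *essential* if its value is nonzero in every rerouting.

**Theorem 3.** There is a number $k$, depending only on $\mathbb F$, such that for every $n$, each instance with sufficiently many essential elements has a $k$-nest of length $n$.

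The proof is completed in Section 4.

A rerouting satisfies $\mu x=-\mu Au=yu=0$, so the definitions are invariant under transposition. Essential elements stay essential under scaling by units and in submatrices. They also stay essential if we take the Schur complement of an invertible submatrix of $A$ in $\left(\begin{smallmatrix}A&x\\y&0\end{smallmatrix}\right)$, provided that the corner entry remains zero. Indeed, a rerouting of the new instance extends to the old one by giving the eliminated elements value zero.

### 2.1 Chains

A *pattern* consists of a set $\Theta$ of row types and column types, matrices $K^+,K^-$ indexed by these types, and vectors $x,y$. Put $\Omega=K^+-K^-$. Two types are *adjacent* if their entry in $\Omega$ is nonzero, and a type without neighbors is *null*. The *profile* of a type lists its entries in $K^+$, in $K^-$, and in $x$ or $y$.

A *chain* with this pattern in an instance consists of disjoint sets $S_0,S_1,\dots,S_m$ of elements, each element having a type, such that the following hold.

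- The entries of $x$ and $y$ are those of the types.
- For a row $r\in S_i$ and a column $c\in S_j$ with $i,j\ge1$, we have $A_{rc}=K^+_{rc}$ if $i>j$, and $A_{rc}=K^-_{rc}$ if $i<j$.
- Each element of $S_0$ has a null type of its own, and its entries on the chain are given by $K^+$.
- All other types, the *block types*, occur in each of the *blocks* $S_1,\dots,S_m$.

For a set $S$ of typed elements put $P=A-K^-$ and $Q=A-K^+$ on $S$. The digraph $\mathcal D(S)$ has an arc $c\to r$ if $P_{rc}\ne0$, and an arc $r\to c$ if $Q_{rc}\ne0$. We call $S$ *connected* if the underlying graph is. Elements of adjacent types are always joined by an arc. An arc between non-adjacent types always has a reverse arc. Arcs between different blocks point forward.

In any block other than the first and the last, the nonzero entries of $P$ and $Q$ are units. For $P_{rc}$ this is clear if $K^-_{rc}=0$. Otherwise an earlier row and a later column of the same types complete $A_{rc}$ to a submatrix with determinant $\pm K^-_{rc}P_{rc}$. The argument for $Q$ is symmetric.

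Consider multipliers supported on a chain. Let $\bar u,\bar\mu$ be their sums by type, and let $u',\mu'$ be the sums over the blocks preceding a block $S$. The values in $S$ are
$$x+K^-\bar u+\Omega u'+Pu_S\qquad\text{and}\qquad y+\bar\mu K^+-\mu'\Omega+\mu_SQ. \tag{1}$$

**Lemma 4.** In a chain with boundedly many types, only boundedly many blocks $S$ have an essential element on a directed cycle of $\mathcal D(S)$.

*Proof.* Suppose that many do. In each, take a shortest cycle through such an element. It has no shortcuts, so $P$ and $Q$ are triangular and invertible on it, after suitable reorderings.

Set $\bar u=\bar\mu=0$. For given $u',\mu'$ there are unique multipliers on the cycle that give all its elements value zero in (1). Adding them to $(u',\mu')$ defines a map on a set of bounded size. The new sums satisfy $x+\Omega u'=-Qu_S$ and $y-\mu'\Omega=-\mu_SP$ on the cycle. Hence they determine the added multipliers, and the map is a permutation.

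After thinning, all blocks give the same permutation. A suitable positive number of blocks therefore takes $(0,0)$ back to $(0,0)$. This is a rerouting in which an essential element has value zero. ∎

### 2.2 Bands

The *band* of a pattern has one *copy* of each type at each rational *time*. The entry of a row and a column is given by $K^-$ if the column is later, and by $K^+$ otherwise.

A finitely supported rerouting of a band, read in order of time, is called a *run*. It is a sequence of *moves*, each of which changes the multiplier sum of one type whose current value is zero. The current values are
$$x+K^-\bar u+\Omega u'\qquad\text{and}\qquad y+\bar\mu K^+-\mu'\Omega, \tag{2}$$
where $(u',\mu')$ passes from $(0,0)$ to $(\bar u,\bar\mu)$, and $y\bar u=0$. Every move can be undone. A type is *essential* if its value is never zero during a run.

Suppose that a pattern has arbitrarily long chains. Then every finite submatrix of its band occurs in them, up to repeated elements of $S_0$, whose multipliers can be added up. Hence the band is consistent, and a type is essential if every block has an essential element of that type. All bands below are consistent.

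**Lemma 5.** The matrix $\Omega$ is consistent, and every neighbor of an essential type is essential.

*Proof.* If a submatrix of $\Omega$ has rank $\rho$ in one coordinate, then its copies at $t$ times form a matrix of rank $t\rho+O(1)$ in that coordinate. So the two ranks agree. If a type has value zero during a run, we can make a move there that gives a chosen neighbor value zero, and then undo it. ∎

**Lemma 6.** The number of profiles among the neighbors of an essential type is bounded in terms of $\mathbb F$.

*Proof.* Suppose that a row type $r$ has many neighbors with distinct profiles. Many of them have distinct columns in $K^+$, or in $K^-$. They are therefore distinguished by rows placed after, or before, all other times that we use.

Repeatedly choose such a row $r_i$ that is not constant on the remaining columns. Retain a largest class of columns with equal entries, and choose $c_i$ outside it. After thinning, $A_{r_ic_j}$ equals $\alpha,\beta,\gamma$ for $i<j$, $i=j$, $i>j$ respectively, with $\alpha\ne\beta$.

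Let the $i$-th block consist of $r_{2i}$ and of copies of $c_{2i+1},r,c_{2i}$ at times $3i,3i+1,3i+2$. After thinning these blocks form a chain. If $\beta\ne\gamma$, then $c_{2i}\to r_{2i}\to c_{2i}$ is a cycle. Otherwise $c_{2i}\to r_{2i}\to c_{2i+1}\to r\to c_{2i}$ is a cycle. Since $c_{2i}$ is essential, this contradicts Lemma 4. ∎

The next section proves the following.

**Theorem 7.** No band has an infinite induced path of essential types.

**Corollary 8.** The number of profiles in the connected component of an essential type is bounded in terms of $\mathbb F$.

*Proof.* Representatives of the profiles induce a connected graph, of bounded degree by Lemma 6. If these graphs were arbitrarily large, they would contain arbitrarily long induced paths. König's lemma would give a band on an infinite path, each of whose initial parts occurs in one of them. Runs are finite, so all its types would be essential. ∎

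## 3 Paths of essential types

We number the types of an induced path by consecutive integers, called *sites*, with rows odd and columns even. After scaling, $\Omega_{j,j\pm1}=\pm1$ for each row $j$. A move at any site $j$ then adds some $\xi\in\mathbb K$ to the value at $j-1$ and subtracts it at $j+1$.

### 3.1 Words

Let $\Gamma$ be the free product of two copies of $(\mathbb K,+)$, the *row letters* and the *column letters*. The values along a path form a word in these letters. Write ${}^hw=hwh^{-1}$. Let $\Gamma_0$ be the normal closure of the row letters. It is the free product of their conjugates ${}^h\mathbb K$ by column letters $h$. Put $\Gamma'=[\Gamma_0,\Gamma_0]$.

**Lemma 9.** Two words on the same finite interval are connected by moves at interior positions if and only if they have the same product in $\Gamma$.

*Proof.* Moves preserve the product. If an interior zero is followed by a nonzero letter, move that letter two positions to the left. Eventually every zero after the first position is followed only by zeros. By the normal form theorem for free products, such a word is determined by its product. ∎

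Let $J$ be a finite interval of sites that begins and ends with a row. A *configuration* assigns a *flow* $f_j$ and a *potential* $h_j$ to each row of $J$. Row $j$ has value $f_j$, and column $j$ has value $h_{j+1}-h_{j-1}$. We complete the word by placing the first potential in front and the negative of the last potential behind. Its product is $\prod_j{}^{h_j}f_j$, and Lemma 9 applies to moves at all sites of $J$. Fix a *base configuration* $(x,h)$ whose column values are $y$.

An *end* is a pair $e=(j,\pm)$ with $j$ a row of $J$. Let $k_e$ be row $j$ of $K^\pm$, restricted to $J$. Define
$$O=\{(k_eu)_e: u\text{ arbitrary}\},\qquad \langle\eta,\delta\rangle=\eta^+\delta^+-\eta^-\delta^- .$$
The pair of configurations $(x+\delta^\pm,h+\eta^\pm)$ is *admissible* if $\delta\in O$, $\eta\in O^\perp$ and $\langle h,\delta\rangle=0$.

Any sequence of moves from the minus configuration to the plus configuration of an admissible pair is a run. Indeed, write $\delta^\pm=K^\pm\bar u$ and $\bar\mu=\eta^+-\eta^-$. The two configurations force the multiplier sums to be $\bar u,\bar\mu$. The condition $\eta\in O^\perp$ says $-\eta^-\Omega=\bar\mu K^+$, as (2) requires, and $\langle h,\delta\rangle=-y\bar u$. The sequence may also use types outside $J$, if their multiplier sums are zero.

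**Lemma 10.** There is an admissible pair whose products $w^-,w^+$ agree modulo $\Gamma'$, and in which the number of ends with both nonzero flow and nonzero potential is bounded in terms of $\mathbb F$.

*Proof.* The rows $k_e$ form a consistent matrix of full column rank. Let $I$ index an invertible submatrix of maximum size. Vectors of $O$ can be prescribed freely on $I$, and vectors of $O^\perp$ outside $I$. Start with the base configuration on both sides.

For $e\in I$ take the vector of $O$ that cancels the flow at $e$ and vanishes on $I\setminus\{e\}$. It changes the class of $w^+(w^-)^{-1}$ in $\Gamma_0/\Gamma'$, an elementary abelian $p$-group of bounded order. Apply these vectors in batches of $p$ with equal effect. Only boundedly many ends of $I$ keep a nonzero flow. The class stays trivial, which implies $\langle h,\delta\rangle=0$.

For $e\notin I$ take the vector of $O^\perp$ that cancels the potential at $e$ and vanishes at the other ends outside $I$. Apply these in batches of $p$ ends with equal sign, flow and potential, whose vectors agree on the ends of $I$ that still have nonzero flow. The class is unchanged, and only boundedly many ends are left over. ∎

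In this pair every subword has bounded reduced length, and some value is zero if $J$ is long. To obtain a contradiction it therefore suffices to supply one missing element of $\Gamma'$ of bounded length.

### 3.2 Types outside the path

Consider a two-way infinite induced path of essential types. Some additional types, with given initial values, *produce* $\omega\in\Gamma$ if moves on the path and at these types turn the zero word into a word with product $\omega$, with multiplier sum zero at each additional type. This uses only a finite part of the path.

For a column $c$ and a row $r$ outside the path, let $\alpha_j=\Omega_{jc}$ and $\beta_i=\Omega_{ri}$ denote their entries on it. By Lemma 6 these vectors have finite support. For a finitely supported word, the potential $h_j$ is the sum of the column values to the left of $j$.

Let $\kappa$ be the value of $c$ plus $\sum_j\alpha_jh_j$. Moves on the path and at $c$ preserve $\kappa$. So a move at $c$ is allowed whenever $\sum_j\alpha_jh_j=\kappa$, and it adds a multiple of $\alpha$ to the flows. By Lemma 9, we may first display any desired factor of the product at the neighbors of $c$, inserting cancelling letters if necessary.

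**Lemma 11.** If $\alpha\ne0$, then its support lies in two consecutive rows, and every row $r$ outside the path satisfies
$$\Omega_{rc}+\sum_{i<j}\beta_i\alpha_j=0,\qquad \Big(\sum_j\alpha_j\Big)\Big(\sum_i\beta_i\Big)=0. \tag{3}$$
The transposed statement holds if $\beta\ne0$.

*Proof.* It is impossible that all of $\Gamma'$ can be produced from all initial values. Otherwise apply Lemma 10 to a long interval, move $w^-$ to the right, and produce $w^+(w^-)^{-1}$. Only finitely many elements can be needed, so there is enough room. Lemma 9 then completes a run containing a zero value.

Let $j$ be the first row with $\alpha_j\ne0$, and let $a={}^h(\alpha_j\xi)$ and $b={}^{h'}\xi'$ be arbitrary. Suppose that $\sum_l\alpha_lh_l=\kappa$ has a solution with $h_j=h$ and $h_{j+2}=h'$. Put $t=\prod_l{}^{h_l}(\alpha_l\xi)$. Display $b$ at row $j+2$, with $b^{-1}$ to the right of all neighbors of $c$. A move by $\xi$ at $c$ gives $aba^{-1}tb^{-1}$. Now display $t$ and remove it by a move by $-\xi$. This inserts the commutator $[a,b]$, and it can do so between any two factors from $\Gamma_0$. Such insertions generate $\Gamma'$.

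If $\alpha_l\ne0$ for some $l>j+2$, the equation is always solvable, a contradiction. This proves the first assertion.

Next suppose that $\gamma=\Omega_{rc}+\sum_{i<j}\beta_i\alpha_j$ is nonzero. Up to sign it is a subdeterminant of $\Omega$, hence a unit. A move by $\eta$ at $r$ changes $\kappa$ by $-\gamma\eta$.

Move the current word far to the left and make the value of $r$ zero. If $\beta\ne0$, a move at a neighbor of $r$ does this. If $\beta=0$, then $\Omega_{rc}=\gamma$, and we use a move at $j$ followed by a move at $c$. Now adjust $\kappa$ by a move at $r$, and insert the desired commutator into the old word. Since a commutator has zero letter sums, we can restore the situation near $c$ and $r$ and undo these preparations. Again all of $\Gamma'$ is produced, so $\gamma=0$.

Reflecting the path gives $\Omega_{rc}-\sum_{i>j}\beta_i\alpha_j=0$. Subtraction yields the second equation. ∎

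Let $N_1$ be generated by the commutators of row letters with elements of $\Gamma_0$. Define $N_2$ by exchanging rows and columns. All conjugates of these groups are normal subgroups of $\Pi=[\Gamma,\Gamma]$.

**Lemma 12.** From any initial value, a column with $\sum\alpha_j\ne0$ produces all elements of some conjugate of $N_1$. Likewise, a row with $\sum\beta_i\ne0$ produces a conjugate of $N_2$. The product of any conjugate of $N_1$ and any conjugate of $N_2$ contains $\Gamma'$.

*Proof.* Up to sign, $s=\sum\alpha_j$ is a subdeterminant of $\Omega$, hence a unit. With all neighbors at potential $h=\kappa/s$, a move by $\xi$ inserts ${}^h(s\xi)$. Inserting such letters and their inverses produces ${}^hN_1$. The case of a row is symmetric.

For a column letter $h$ and a row letter $g$ we have ${}^hN_1={}^{hg}N_1$ and ${}^gN_2={}^{hg}N_2$. So it suffices to treat $N_1N_2$. The commutators $[\xi,\eta]$ of a row letter and a column letter generate $\Pi$. Modulo $N_1N_2$ they are additive in both arguments. Expanding $[\xi+\xi',\eta+\eta']$ in two ways shows that $\Pi/N_1N_2$ is abelian. Finally, $\Gamma_0$ is generated by $\Pi$ and the row letters, which are central modulo $N_1$. Hence $\Gamma'\subseteq[\Pi,\Pi]N_1\subseteq N_1N_2$. ∎

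### 3.3 The limit band

Assume now that Theorem 7 fails for a band with sites $\mathbb N$. For non-consecutive sites write $K$ for $K^+=K^-$.

Consider an ultrapower $\mathbb N^*$ with respect to any ultrafilter. Its elements are classes $j=[j_\iota]$, and all data extend to it. For nonstandard $j$ we call $j+\mathbb Z$ a *segment*. For sites $r,c$ that are not both standard, define
$$\hat K^+_{rc}=\lim_\nu\lim_\iota K_{r_\iota c_\nu},\qquad \hat K^-_{rc}=\lim_\iota\lim_\nu K_{r_\iota c_\nu}.$$
For two standard sites put $\hat K^\pm=K^+$, so that standard sites are null. For nonstandard $r$, row $r$ of $\hat K^+$ is the extension to $\mathbb N^*$ of the function $d\mapsto\lim_\iota K_{r_\iota d}$ on $\mathbb N$. The same holds for columns of $\hat K^-$.

Given a finite set $X$ of nonstandard sites, we can choose indices $\iota_1,\iota_2,\dots$ successively so that all limits relative to earlier choices are attained. The sets $X_{\iota_1},X_{\iota_2},\dots$ then form a chain with pattern $\hat K^\pm$, to whose $S_0$ we may add finitely many standard sites chosen in advance. Hence this *limit band* is consistent, and its nonstandard sites are essential. Components and neighbors below refer to $\hat\Omega=\hat K^+-\hat K^-$.

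**Lemma 13.**

(a) The copies of the nonstandard sites admit a linear order $\prec$ such that their entries in the original band equal $\hat K^+$ if the column precedes the row, and $\hat K^-$ otherwise. On each segment, either $\hat K^\pm=K^\pm$ and $\prec$ follows time, or $\hat K^\pm=K^\mp$ and $\prec$ reverses time.

(b) Any two segments in one component are matched by a translation or reflection under which *corresponding* sites have the same neighbors. In each component, all corresponding rows of $\hat\Omega$ are proportional, or all corresponding columns are.

(c) The segments of a component are linearly ordered by $\prec$. Let $n\in\mathbb N^*$, and consider those meeting $[1,n]$. If there are any, one is highest. Each has an immediate successor unless it is highest, and an immediate predecessor unless it is lowest.

*Proof.* (a) In the chain above, take each site at finitely many times. Lemma 4 shows that the resulting digraph is acyclic. So the digraph on all copies has a topological order $\prec$.

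For consecutive sites both entries $K^+\ne K^-$ occur, so $\{\hat K^\pm\}=\{K^\pm\}$, and their copies are ordered by time or by reversed time. By transitivity the direction is the same throughout a segment, for all copies with different times. For non-consecutive sites both orders thus occur, giving $\hat K^+=\hat K^-=K$.

(b) By (a), every segment $\mathcal P$ is an induced path, so Lemma 11 applies. By the second equation of (3) and symmetry, assume $\sum\beta_i=0$ for all rows. Then each $\beta$ is $g$ times some row $j$ of $\mathcal P$, with $g$ zero or a unit. The first equation gives $\Omega_{rc}=g\alpha_j$ whenever $\alpha$ or $\beta$ is nonzero.

Consequently, every row of the component is a unit multiple of a row of $\mathcal P$. Each column has two non-proportional neighbors on its own segment, and hence exactly two consecutive neighbors on $\mathcal P$. The assertions follow.

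(c) An entry between neighbors on different segments does not depend on time. By (a), one of the segments therefore precedes the other entirely.

Fix a row $r$ on a segment meeting $[1,n]$. Increase $n$ by a standard number so that the corresponding rows on all segments meeting $[1,n]$ are smaller than $n$. Those above $r$ are exactly the rows $r'<n$ with $|r'-r|>2$ and $K_{r,r'\pm1}\ne\hat K^+_{r,r'\pm1}$ for both signs. They form an internal set.

By Lemma 6, these rows have finitely many restrictions to the standard columns, which finitely many entries distinguish. The restriction determines the row of $\hat K^+$. So the relation $r''\prec r'$, which says $K_{r',r''+1}=\hat K^+_{r',r''+1}$, is internal as well. By Łoś's theorem, an internal linear order on a subset of $[1,n]$ has a maximum, successors and predecessors, just as a finite one does. ∎

A copy of a site lying $\prec$-above given copies of its neighbors has the entries of one of its two ends. We call this the *upper* end and the other one the *lower* end.

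### 3.4 Excluding the path

*Proof of Theorem 7.* We distinguish two cases.

**Case 1: some limit band has non-proportional corresponding columns, and some limit band has such rows.** The product ultrafilter gives both in one limit band, necessarily in different components. Choose an odd $n$ beyond these four sites. Let $\mathcal P_1,\mathcal P_2$ be the highest segments of the two components that meet $[1,n]$.

One of the two columns, $c$, is not proportional to its counterpart on $\mathcal P_1$, so its entries on $\mathcal P_1$ have nonzero sum. Similarly we obtain a row $r$ for $\mathcal P_2$. Let $W_i\subset\mathcal P_i$ be long finite intervals around the neighbors of $c$ and $r$. Increase $n$ by a standard even number so that they lie in $[1,n]$.

Fix an index $\iota$ at which the finitely many relations used below hold, and let $J=[1,n_\iota]$. We claim that runs on $J$ may be extended by moves in $W_1\cup\{c\}$ with multiplier sum zero at $c$. These moves come at the end if $\prec$ follows time on $\mathcal P_1$, and at the beginning otherwise.

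To see this, perform each such move at a fresh site $j_\nu$, choosing the indices $\nu$ successively as before. As $\mathcal P_1$ is highest, the upper copies of $j\in W_1$ have on $[1,n]$ the entries $\hat K^+$ if $j$ is a row, and $\hat K^-$ if it is a column. These are precisely the entries of $j_\nu$ on $J$. So $j_\nu$ acts on $J$ as a further upper copy of $j_\iota$. By Lemma 13(a), the fresh sites also have the right entries among themselves. All $c_\nu$ have the same entries on $J$, so they have no effect there.

The same applies to $W_2\cup\{r\}$. The two extensions do not interfere, because $\hat\Omega$ vanishes between the components.

Take the pair from Lemma 10 for $J$, and work inwards from its configurations. The subword on $W_1$ has bounded reduced length, so we can clear the middle of $W_1$. By Lemma 12 we can then multiply the product on that side, from the left, by elements of a certain conjugate of $N_1$. In $W_2$ we can do the same for a conjugate of $N_2$. This conjugate is normal in $\Pi$, so it is unaffected by the first insertion.

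By Lemma 12, suitable choices make the two products equal. Only boundedly many situations can occur, so the lengths of the $W_i$ can be fixed in advance. Lemma 9 completes a run containing a zero value, a contradiction.

**Case 2: up to transposition, corresponding rows are proportional in every limit band.** Let $\mathcal S$ be a finite set of functions on the columns. Two distinct ends $e,e'$ of $J=[1,n]$ are *partners* if, for some unit $g$, the vector $k_{e'}-gk_e$ agrees on $J$ with a member of the span of $\mathcal S$. An end $(j,\pm)$ is *bad* unless it and $(j+2,\pm)$ have partners that are again consecutive ends.

We claim that, for some $\mathcal S$, the number of bad ends is bounded in $n$. Suppose not. For every $\mathcal S$, every finite coloring of the ends and every $l$, there are then an $n$ and three bad ends of one color, at distance more than $l$ from each other and from $1,n$. These conditions have the finite intersection property. Take an ultrafilter on the tuples $(n,e_1,e_2,e_3)$ containing all of them.

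The three ends have equal profiles in the limit band. They lie on three segments of one component, and they are all upper or all lower. Suppose that they are upper; the other case is symmetric. By Lemma 13(c), one of their segments $\mathcal P$ has a successor $\mathcal P'$ that does not contain $n$.

Let $e$ be the upper end of a row $r\in\mathcal P$, and let $e'$ be the lower end of the corresponding row $r'\in\mathcal P'$, where $\hat\Omega_{r'}=g\hat\Omega_r$. At each column of $[1,n]$, the entries of $k_e$ and $k_{e'}$ are both given by $\hat K^+$ or both by $\hat K^-$. Hence
$$k_{e'}-gk_e=\hat K^+_{r'}-g\hat K^+_r\quad\text{on }[1,n].$$
The right side is the extension of a function on $\mathbb N$. Applying this to two consecutive rows shows that one of our ends is not bad for some $\mathcal S$ of size at most two. This contradiction proves the claim.

Fix such an $\mathcal S$. The $n+1$ vectors $k_e$ have rank $(n-1)/2$, so partnership has at least $n/2-O(1)$ equivalence classes. Only boundedly many are singletons. Hence all but boundedly many *exceptional* ends lie in classes consisting of two ends that are not bad.

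The other ends form boundedly many intervals. After halving any interval that is mapped to itself, partnership matches these intervals in pairs $(I,I')$ by translations or reflections.

Let $O_1$ consist of all $\delta$ that vanish at the exceptional ends and satisfy $\delta_{e'}=g\delta_e$ for each pair of partners. The group $O\cap O_1$ has bounded index in $O$. Since $|O_1|\le|\mathbb K|\,|O|$, it also has bounded index in $O_1$. Moreover, $O^\perp\cap O_1^\perp=(O+O_1)^\perp$ has bounded index in $O_1^\perp$. So the admissible $(\delta,\eta)$ in $O_1\times O_1^\perp$ form a subgroup of bounded index. We embed the quotients, for all $n$, in one finite group.

For partners $e\in I$ and $e'\in I'$, some member of $O_1\times O_1^\perp$ supported on $\{e,e'\}$ cancels the flow at $e$ and the potential at $e'$. Applying it *switches off* the pair. The *weight* of the pair consists of the class of this member in the quotient, together with the resulting flow at $e'$.

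Encode $(I,I')$ by a string with one symbol per pair. The symbol records the base flows and potentials at both ends, and the sums of the weights before and including that pair. For infinitely many $n$ the following data coincide: the arrangement of intervals and exceptional ends, the matching with its directions, the base data at exceptional ends, and the total weights.

By Higman's lemma [12], there are $n<n'$ among these such that each string for $n$ is a subsequence of the corresponding string for $n'$. In $[1,n']$, switch off all pairs outside these subsequences.

Every maximal stretch of switched pairs has weight zero, so the result is admissible. On $I$ such a stretch has zero flows. On $I'$ it has zero potentials and total flow zero. Thus it contributes nothing to either product, and both products equal that of the base configuration on $[1,n]$. Lemma 9 gives a run containing a zero value, a contradiction. ∎

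## 4 Finding separations

A chain is *good* if every block is connected and contains an essential element of a fixed non-null type $\zeta$. Its *order* is the number of profiles of its block types.

### 4.1 Good chains

**Lemma 14.** There is a number $k$, depending only on $\mathbb F$, that bounds the order of every pattern with arbitrarily long good chains.

*Proof.* Extend the pattern linearly to the finitely many formal $\mathbb K$-combinations of row types and of column types. Choose a maximal set $\Theta'\supseteq\Theta$ of combinations for which there are arbitrarily long chains whose blocks each contain a *core*. By this we mean a connected set containing all block types of $\Theta$ and an essential element of type $\zeta$.

Let $\Lambda$ be the component of $\zeta$ in $\Theta'$. By Corollary 8, it suffices to show that every block type of $\Theta$ lies in the span of $\Lambda$.

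Otherwise take, in each core, a shortest path $e_0,\dots,e_d$ from a type in $\Lambda$ to a type outside its span. After thinning and possibly transposing, $e_0$ is a column and the types of $e_0,e_d$ are fixed. Let $\theta\in\Lambda$ be a neighbor of the type of $e_0$.

A type in the span of $\Lambda$ that has a neighbor belongs to $\Lambda$. So the inner elements of the path are null. The types of $e_0$ and $e_d$ are not adjacent either. Hence $\Omega$ vanishes on the path, and $P=Q$ is supported on its edges.

Let $Y$ be the whole path if $d$ is odd, and the path without $e_0$ if $d$ is even. Then $P$ is invertible on $Y$. Let $R$ be its inverse, summed by types. After thinning, $R$ is the same in all blocks.

Put $v=x+K^-\bar u+\Omega u'$. Giving the rows of $Y$ value zero adds $-Rv$ to $u'$, and this does not change $Rv$. So $p$ such blocks contribute zero in total.

Form groups of $p+2$ blocks. In each group, eliminate the sets $Y$ of all blocks except the second and the last by a Schur complement. By the preceding paragraph, the eliminated submatrix is invertible and the corner entry remains zero. Keep the last block, whose entries are unchanged, and one more element.

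- If $d$ is even, keep $e_0$ from the first block. Its new type is the kernel vector of $P$ on the path, normalized at $e_0$ and summed by types.
- If $d$ is odd, keep a row of type $\theta$ from the second block. Its new type is $\theta-\theta\Omega R$.

In both cases the new type is a unit multiple of the type of $e_d$ plus a member of the span of $\Lambda$, and it has a neighbor in $\Lambda$. So it does not belong to $\Theta'$. After thinning, the groups contradict the maximality of $\Theta'$. ∎

**Lemma 15.** In a good chain there is a directed path within $S_i\cup\dots\cup S_j$ from every element of $S_i$ to every element of $S_j$, whenever $j-i\ge d:=2|\Theta|+2$.

*Proof.* Arcs between different strong components join adjacent types. Hence every strong component of a block contains a non-null element. From a non-null element we reach all elements of adjacent types in later blocks, and all elements of its own type from two blocks later on.

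Let $\Theta_l$ be the set of non-null types all of whose elements in $S_l,S_{l+1},\dots$ are reached. Then $\Theta_{i+2}\ne\emptyset$. If a non-null type is missing from $\Theta_l$, connectivity of $S_l$ gives a missing one that is adjacent to a type in $\Theta_l$ or shares a strong component with one. It belongs to $\Theta_{l+2}$. The claim follows. ∎

We also use the following consequence of the connectifier theorem [1, Section 5]. If a connected bipartite graph has many marked vertices, then it has an induced subgraph that is one of the following:

- a subdivided star with many leaves, all marked, and no other marked vertex except possibly the center;
- a disjoint union of many paths, each having exactly its two ends marked.

The second outcome is obtained from the path and caterpillar outcomes of that theorem.

### 4.2 Growing a chain

*Proof of Theorem 3.* Consider instances with many essential elements, which we may assume to be rows. We must find long $k$-nests. Many equal rows give a long $1$-nest, so assume that many are distinct.

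As in Lemma 6, choose essential rows $z_i$ and columns $c_i$ with $A_{z_ic_i}\ne A_{z_jc_i}$ for $j>i$. After thinning, the sets $\{z_i,c_i\}$ form a chain with arcs $z_i\to c_i$. By Lemma 4 the two types are adjacent, so the chain is good.

By Lemma 14, we can choose long good chains $S_0,S_1,\dots,S_m$ of maximum order in our instances. Let $z_i\in S_i$ be essential, and identify block types with equal profiles. Move one element of each type from the first and from the last block into $S_0$, and discard these two blocks. We call the moved elements the early and late *references*.

An element *splits* a typed set if it has different entries on two elements of the same type. Maximality has two consequences.

**(A)** An element splits only boundedly many blocks of a good chain with this pattern. Otherwise we could add it to $S_0$, refine the types, and increase the order.

**(B)** Suppose that we enlarge the blocks and $S_0$, and obtain a long good chain with boundedly many types. Then every new block type has the profile of an old one.

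Let $U\supseteq S_1\cup\dots\cup S_m$ be a maximal set, disjoint from $S_0$, to which the block types can be extended so that:

1. each element has the entries of its type on $S_0$ and in $x$ or $y$;
2. $U$ is connected;
3. no $z_i$ lies on a directed cycle of $\mathcal D(U)$.

By Lemma 4, such a set exists after boundedly many blocks have been discarded.

Order the strong components of $\mathcal D(U)$ topologically. By Lemma 15, an interval containing $2d+1$ of the $z_i$ contains a whole block. Cut $U$ into many intervals $U_1,U_2,\dots$, each containing a whole block.

Every strong component has a non-null element, which is joined to that block by an arc. Hence the $U_i$ form a good chain with the same pattern. Put $V_i=U_i\cup U_{i+1}$.

Suppose that only boundedly many $V_i$ are split by elements outside $U$. Then a long interval of indices has no such splits. The unions $U_a\cup\dots\cup U_b$ within it are split by no outside element, so their connectivity is at most the number of block types. They form a long $k$-nest, as required.

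Otherwise many $V_i$ are split by elements $e_i\notin U$. By (A), each $e_i$ splits boundedly many $V_j$. So we may assume that the $e_i$ are distinct, that they are all rows or all columns, and that their indices are far apart. An element that splits a set has arcs both to and from it, whichever type it is given. Three cases remain.

**Case 1: many $e_i$ split only sets $V_j$ with $|j-i|\le2d$.** After thinning, the sets
$$G_i=U_{i-2d}\cup\dots\cup U_{i+2d+1}\cup\{e_i\}$$
form a good chain. By (B) we can give $e_i$ an old type. Since $e_i$ splits no distant $V_j$, its entries on $U\setminus G_i$ are those prescribed by that type and its position. By Lemma 4, some $G_i$ has no essential element on a directed cycle. Then $U\cup\{e_i\}$ contradicts the maximality of $U$.

**Case 2: many $e_i$ split sets $V_{j(i)}$ with $|j(i)-i|>2d$, for distinct $j(i)$.** We may assume that all the sets $V_i,V_{j(i)}$ are disjoint. Among the intervals with ends $i,j(i)$, either many are disjoint or many have a common point.

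In the first situation, use as blocks the unions of the $V_l$ over these intervals, together with $e_i$. After thinning they form a chain. By Lemma 15, each has a directed cycle through an essential element, contradicting Lemma 4.

In the second situation all left ends precede all right ends, and we may assume that the right ends are monotone in the left ends. Use the blocks $V_i\cup V_{j(i)}\cup\{e_i\}$, with a fresh copy of the types on the right part. After thinning this is a good chain. The fresh copy of $\zeta$ is adjacent to a fresh type of the right part, whereas no old type is. This contradicts (B).

**Case 3: many $e_i$ split the same set $V_j$.** By symmetry assume $i<j-2d$. By thinning and (B), the sets $V_i\cup\{e_i\}$ form a good chain in which $e_i$ has an old type $\theta$.

Add the $e_i$ as marked vertices to the underlying graph of $V_j$. Join $e_i$ to those elements on which its entry differs from that of the earlier elements of type $\theta$ in $U$. The resulting graph is connected and bipartite, so we can apply the connectifier theorem.

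Different paths or legs in its outcome are non-adjacent, so the entries between them depend only on types. After thinning, their elements in $V_j$ can therefore be added to separate blocks, with fresh null types. Every path edge then gives arcs in both directions.

If we obtain many paths between marked vertices, the argument of Case 2 applies, with a path in place of $e_i$.

Otherwise we obtain a star with center $v$. Adding to each $V_i$ the leg that starts at $e_i$, without $v$, gives a long good chain. The neighbor of $v$ on each leg distinguishes $v$ from some element $v'$, chosen as follows.

- If $v\in V_j$, take an element of the same type from $U_{j-1}$, or the corresponding late reference.
- If $v=e_l$, take an element of type $\theta$ from $V_l$.

After thinning, $v'$ is the same for all legs. No element of the remaining sets $V_i$ distinguishes $v$ from $v'$. Adding $v,v'$ to $S_0$ and thinning again therefore contradicts (B). ∎

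## 5 Forbidden minors

From now on $\mathbb F=\mathrm{GF}(p)$. Forbidden minors are 3-connected, and their duals are forbidden minors too. We use two published results.

**Theorem 16** (Ben-David and Geelen [2]). For every $k$, the lengths of the $k$-nests in forbidden minors for $\mathbb F$ are bounded.

**Theorem 17** (Geelen and Whittle [10]). For every $n$, the number of inequivalent $\mathrm{GF}(p)$-representations of a 3-connected matroid without a $2$-nest of length $n$ is bounded in terms of $n$ and $p$.

The result in [10] is stronger. It only excludes large swirl-like flowers, and each of these displays a long $2$-nest. This is the only place where we need the field to be prime.

### 5.1 Deleting many elements

**Lemma 18.** Consider an infinite sequence of forbidden minors $M$ of increasing size. Up to duality, $M$ has a coindependent set $D$ of many elements such that the matroids $M\backslash D'$, for $\emptyset\ne D'\subseteq D$, are connected and have a bounded number of inequivalent representations.

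*Proof.* Series reductions do not change the number of representations. By Theorem 17, it suffices to make each $M\backslash D'$ connected, with a 3-connected cosimplification whose $2$-nests have bounded length.

By Theorem 16 the branch-width of $M$ tends to infinity, so $M$ has a tangle whose order tends to infinity. We recall its standard properties [5]. It designates one side of each low-order separation as *small*. Unions and subsets of small sets are small, as long as their connectivity is low. The function
$$\tau(X)=\min\{\lambda(Y): X\subseteq Y,\ Y\text{ small}\},$$
suitably truncated, is the rank function of a matroid of unbounded rank. Its flats of low rank are small and satisfy $\lambda=\tau$.

**Case 1: many elements lie in no cocircuit of bounded $\tau$-rank.** Choose $D$ among them so that no cocircuit of $\tau$-rank at most $|D|+2$ meets $D$. Let $S$ be the small side of a separation of $M\backslash D'$ with connectivity at most two. Then $S\cup D'$ contains no cocircuit meeting $D'$. So the other side spans $D'$, and $S$ has the same connectivity in $M$. The required properties are inherited from $M$.

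**Case 2: neither $M$ nor its dual is in Case 1.** There are many $\tau$-independent elements $d_i$, each lying in a circuit and a cocircuit whose union $C_i$ has bounded $\tau$-rank.

Among all $\tau$-closures $T$ of boundedly many $C_i$, choose one that minimizes a rank $j$ attained by many $C_i$ over $T$. By minimality, we can greedily select many of these $C_i$ whose ranks over $T$ add up, with $d_i\notin T$. Write their closures over $T$ as $T\cup Y_i$, with $Y_i$ disjoint from $T$. By submodularity,
$$\lambda\Big(T\cup\bigcup_{i\in I}Y_i\Big)=\tau\Big(T\cup\bigcup_{i\in I}Y_i\Big)=\lambda(T)+j|I|. \tag{4}$$
Since $T$ is $\tau$-spanned by circuits and cocircuits, each of its elements is in the $\tau$-closure of the others.

Represent $M$ restricted to $T\cup\bigcup Y_i$. The intersections $\operatorname{span}T\cap\operatorname{span}Y_i$ lie in a space of dimension at most $\lambda(T)$. After thinning they coincide, and likewise in the dual. Hence, for $X\subseteq Y_i$ and $l\ne i$,
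$$Y_i\cap\operatorname{cl}(T\cup X)\subseteq\operatorname{cl}(Y_l\cup X),\quad\text{and the same holds for }\operatorname{cl}^*. \tag{5}$$

*Choosing between deletion and contraction.* Fix $e=d_i$. Call a nonempty set $Z\subseteq Y_i\setminus\{e\}$ *loose* in $M\backslash e$ if $\lambda_{M\backslash e}(T\cup Z)\le\lambda(T)$. Since $T$ is a flat, this implies $e\in\operatorname{cl}^*(T\cup Z)$. Loose sets in $M/e$ are defined dually. We use the Bixby–Coullard inequality [14]
$$\lambda_{M\backslash e}(X)+\lambda_{M/e}(Y)\ge\lambda(X\cap Y)+\lambda(X\cup Y\cup\{e\})-1. \tag{6}$$

If $Z_1$ is loose in $M\backslash e$ and $Z_2$ is loose in $M/e$, then (6) gives $Z_1\cap Z_2=\emptyset$. Applying (5) with two different indices $l$ yields a circuit and a cocircuit that meet only in $e$. This is impossible, so one of the two minors has no loose set.

By Bixby's lemma [14], assume that $M\backslash e$ has no 2-separation with at least three elements on each side. If the same holds for $M/e$, choose a minor without loose sets.

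Otherwise let $Y$ be small with $|Y|\ge3$ and $\lambda_{M/e}(Y)\le1$. Then $\tau(Y\cup\{e\})=2$, so $|Y\cap T|\le1$. Let $Z$ be loose in $M\backslash e$, and put $X=T\cup Z$. Inequality (6) gives $\lambda(X\cap Y)\le1$, so $|X\cap Y|\le1$. Applied to the complement of $Y$, it then gives $\lambda(X\setminus Y)\le\lambda(T)$. As $X\setminus Y$ $\tau$-spans $T$, it lies in $T$. Hence $|Z|=1$.

After thinning and possibly dualizing, we thus have the following for all $i$. Every 2-separation of $M\backslash d_i$ has a series pair as one side, and every loose set is a singleton.

*Connectivity after deletion.* Let $D$ contain a third of the $d_i$, and call the remaining indices *spare*. Let $M'=M\backslash D'$ with $D'=\{d_i:i\in I\}\subseteq D$, and write $\lambda'$ for its connectivity. By (5), $d_i$ is spanned by $(Y_i\setminus\{d_i\})\cup Y_l$ for every spare $l$. In particular, $D$ is coindependent.

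Let $Z$ be the set of loose elements for the indices in $I$. It lies in $\operatorname{cl}^*_{M'}(T)\setminus T$, so it meets boundedly many series classes of $M'$.

Let $(S,\bar S)$ be a separation of $M'$ with $S$ small and $\lambda'(S)\le2$. Put $Y=\bigcup_{i\in I}Y_i\setminus D'$ and $\phi(X)=\lambda'(T\cup X)-\lambda(T)$. By (4), $\lambda'(T\cup S\cup Y)\ge\lambda'(T\cup Y)$. Submodularity therefore gives
$$\phi(S\cap Y)\le\phi(S)\le\lambda'(S).$$
Also by (4), $\phi(Y)=\sum_i\phi(Y\cap Y_i)$. For a submodular function this implies $\phi(S\cap Y)=\sum_i\phi(S\cap Y_i)$. Each summand is nonnegative and has the same value as in $M\backslash d_i$. Hence $S_0=S\setminus Z$ meets $Y_i$ for at most $\lambda'(S)$ indices $i\in I$. Let $D_0$ contain the corresponding $d_i$.

Since $\tau(S)\le|D'|+2$, the set $\bar S$ contains a spare $Y_l$. By (5), $Z\subseteq\operatorname{cl}^*_{M'}(\bar S)$, and the complement of $S_0$ in $M'$ spans $D'\setminus D_0$. Thus
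$$\lambda_{M\backslash D_0}(S_0)=\lambda'(S_0)\le\lambda'(S),\qquad |D_0|\le\lambda'(S). \tag{7}$$

If $\lambda'(S)=0$, then $S_0=\emptyset$ and $S$ consists of loose coloops. These would already be coloops of the respective $M\backslash d_i$, so $S=\emptyset$.

If $\lambda'(S)=1$, then $S_0$ has at most one element or is a series pair, and it is independent. Hence $S\subseteq\operatorname{cl}^*_{M'}(\bar S)$, and $S$ lies in one series class. So $M'$ is connected, and its cosimplification is 3-connected.

Finally, (7) gives $\lambda_M(S_0)\le4$. A long $2$-nest in the cosimplification would therefore give a long $4$-nest in $M$, contradicting Theorem 16. ∎

### 5.2 Comparing two matroids

*Proof of Theorem 2.* Suppose that there are infinitely many forbidden minors, and take $M$ and $D$ from Lemma 18. Let $b$ bound the numbers of representations there.

For $e\in D$ choose a representation $\rho_e$ of $M\backslash e$ by column vectors. After thinning, row operations and scaling, many $\rho_e$ are identical outside $D$. Scale their columns in $D$ so that the first nonzero entry is $1$. Say that $e,e'$ *conflict* if $\rho_e$ and $\rho_{e'}$ differ at some $f(e,e')\in D\setminus\{e,e'\}$.

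Suppose that many elements conflict pairwise. With positive probability, a random set $D'$ of $b+1$ of them contains no $f(e,e')$ with $e,e'\in D'$. The corresponding representations of $M\backslash D'$ are pairwise inequivalent. Indeed, an equivalence would fix every point of the connected spanning restriction $M\backslash D$, and would therefore be scalar. This contradicts the choice of $b$.

By Ramsey's theorem there is thus a set $D_1$ of many elements without conflicts. Their representations combine to a represented matroid $N$ on $E(M)$ with
$$N\backslash e=M\backslash e\qquad\text{for all }e\in D_1. \tag{8}$$

Since $N\ne M$, some set $X$ is a basis of exactly one of them, and $D_1\subseteq X$ by (8). Fix $c\in D_1$. The set $X\setminus\{c\}$ is independent in $M\backslash c$, so adding an element $r$ extends it to a common basis $B$. Choose $f\notin B\cup\{c\}$.

Both $M\backslash f$ and $N\backslash f$ are representable. Their matrices with respect to $B$ are the coordinates of a matrix
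$$\begin{pmatrix}A&x\\y&\nu\end{pmatrix}$$
over $\mathbb K$, with last row $r$ and last column $c$. By (8), $A$ is consistent. By the choice of $X$, exactly one coordinate of $\nu$ is zero.

We claim that every $e\in D_1\setminus\{c\}$ is an essential row of $(A,x,y)$. Suppose that $e$ has value zero in a rerouting $(u,\mu)$. In both matroids, contract the rows of $A$ with nonzero value and the columns with nonzero multiplier. Delete all other elements of $A$, including $e$.

Up to signs, the linear dependencies before these operations are the vectors
$$(Av+xt,\;yv+\nu t,\;v,\;t).$$
The choice $v=ut$ vanishes on the deleted elements. Conversely, any dependency vanishing there satisfies $\mu(Av+xt)=0$ and $(y+\mu A)v=0$. Since $\mu x=0$, this gives $yv=0$.

So the two minors on $\{r,c\}$ are represented by the two coordinates of $\nu$, and $c$ is a loop in exactly one of them. As $e$ was deleted, this contradicts (8) and proves the claim.

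By Theorem 3, $A$ has a long $k$-nest. Since $A$ represents $M/r\backslash\{c,f\}$, this is a $(k+3)$-nest in $M$, contradicting Theorem 16. ∎

## 6 Conclusion

Over every prime field, a matroid that is not representable has a certificate from a finite list of minors. Sections 2–4 hold for all finite fields, so the only obstacle to treating the remaining ones is the counting of representations. Theorem 17 itself fails over non-prime fields because of free spikes, and a substitute would have to exclude long nests of higher order. It would also be desirable to replace the compactness arguments of Section 3 by explicit bounds.
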